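\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cas}{Cas}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}

\title{\bf Classification of neighbourhoods of singular leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A singular foliation or a Poisson structure is locally the product of a leaf and a transverse model. How these products fit together along a whole leaf has been understood for formal neighbourhoods, and for smooth ones under special assumptions on the model or on the holonomy.

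We classify the smooth germs, for every embedded leaf and every transverse model. Germs of singular foliations correspond bijectively to principal bundles over the leaf, whose structure group is a finite dimensional Lie group attached to the model. For Poisson structures there are in addition an obstruction of degree three and an invariant of degree two, both with coefficients in Casimir functions.

As an application we obtain versions of Reeb's stability theorem that require no compactness.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The germ of a regular foliation along an embedded leaf $L$ is determined by its holonomy representation (\cite{Haefliger}). Reeb's local stability theorem is a special case. For singular foliations and for Poisson structures, the splitting theorems (\cite{AS}, \cite{AZ1}, \cite{Weinstein}) describe a neighbourhood of a point of $L$ in terms of a \emph{transverse model}. The semi-local problem is to find all germs along $L$ with a given transverse model. The extension of Reeb's theorem to singular foliations was put forward as a goal by Androulidakis and Zambon in \cite{AZ1}.

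For foliations the problem has been solved at the formal level. Laurent-Gengoux and Ryvkin proved formal stability theorems for simply connected leaves (\cite{LR}). Fischer and Laurent-Gengoux classified formal neighbourhoods in terms of outer holonomy and a principal bundle (\cite{FL}). The smooth results known to us concern special situations, such as foliations tangent to a hypersurface to a given order (\cite{Francis}, \cite{BPW}) and singular Riemannian foliations (\cite{MRS}). For Poisson structures, Vorobjev described a neighbourhood of a leaf by coupling data and obtained criteria for equivalence (\cite{Vorobjev1}, \cite{Vorobjev2}, see also \cite{Brahic}). Crainic and M\u{a}rcu\c{t} proved a linearization theorem under compactness assumptions (\cite{CM}).

We solve the smooth problem with no assumption on the embedded leaf or on the transverse model. To the model we attach a finite dimensional Lie group $\Gamma$, which may have uncountably many components. Germs of singular foliations along $L$ are in bijection with principal $\Gamma$-bundles over $L$, see Theorem \ref{thm:foliations} in Section \ref{s:tubular}. In the Poisson case such a bundle occurs if and only if a class in $H^3(L,\Cas)$ vanishes, and germs with the same bundle are compared by a class in $H^2(L,\Cas)$. Here $\Cas$ is a local system of Casimir functions; see Theorem \ref{thm:poisson} in Section \ref{s:connection}.

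If $L$ is simply connected, first order data suffice (Corollaries \ref{cor:reeb} and \ref{cor:poisson}). For instance, a foliation whose transverse model has analytic generators without linear part is a product near $L$. This is a smooth version of a formal theorem of \cite{LR}. A foliation is linearizable along $L$ as soon as its transverse model is linearizable, and the same holds for Poisson structures up to a twist by Casimir functions.

Our method is the one by which Sch\"atz proved the invariance of the BFV-complex (\cite{Schaetz}). Two auxiliary choices are joined by a path. The path gives a Maurer-Cartan element over the interval, and the $dt$-component of this element is an inner symmetry that can be integrated on the level of germs. We use this for tubular neighbourhoods, for connections and for lifts of bundle isomorphisms. For the last choice it is not clear that a path exists, or even that there is anything to choose from. The new ingredient, Proposition \ref{prop:soft}, settles both points: a certain sheaf of groups of germs of diffeomorphisms is soft. It takes the place of the order by order arguments of the formal theory.

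Several tools are borrowed. For foliations, $\Gamma$ is the group of holonomy transformations of \cite{AZ2}, and the exponential parametrization in Section \ref{s:small} comes from \cite{AS}. The idea of combining it with a lower bound for periods (\cite{Yorke}) is due to Debord (\cite{Debord}), who used it to prove that the holonomy groupoid is smooth along the leaves. In the Poisson case we use Karasev's symplectic realization (\cite{Karasev}) instead.

\section{Preliminaries}\label{s:pre}

In this Section we fix conventions on germs, introduce the symmetries of a transverse model and recall the description of Poisson structures by coupling data.

\subsection{Germs and Families}

Everything is smooth, and $I:=[0,1]$. Let $L$ be a connected closed embedded submanifold of $M$; an embedded leaf is closed in a suitable neighbourhood. Objects on $M$ are considered as germs along $L$, and \emph{isomorphisms of germs are required to be the identity on $L$}. A compatible collection of germs at the points of $L$ has a representative on a neighbourhood of $L$ (\cite[II.3.3]{Godement}). A time-dependent vector field that vanishes on $L$ has a flow for all $t\in I$, as a germ along $L$.

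Let $V:=\R^d$, and let $\m$ be the ideal of germs of functions at $0\in V$ that vanish at $0$. A \emph{family} over a manifold $U$ is a germ along $U\times\{0\}\subset U\times V$ of a function, of a vector field tangent to the fibres $V$, or of a fibre-preserving diffeomorphism that fixes $U\times\{0\}$.

\subsection{Transverse Models}\label{ss:models}

We treat two cases at the same time. In each of them there is a vector space of \emph{potentials} $\lambda$. A potential defines a germ of a vector field $X_\lambda$ on $V$, and it has a \emph{leading term} $\lambda^\circ$ in a finite dimensional vector space $W$.

\medskip\noindent{\bf Foliation case.}
The model is a finitely generated module $\cT$ of germs of vector fields that vanish at $0$, closed under the Lie bracket. Fix generators $X_1,\dots,X_r$ that induce a basis of $\cT/\m\cT$. A potential is an $r$-tuple of germs of functions, and
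\[
X_\lambda:=\sum_i\lambda_iX_i,\qquad \lambda^\circ:=\lambda(0)\in W:=\R^r .
\]

\noindent{\bf Poisson case.}
The model is a germ of a Poisson structure $\pi_V$ that vanishes at $0$. A potential is an element of $\m$, and
\[
X_\lambda:=\{\lambda,\cdot\},\qquad \lambda^\circ:=d_0\lambda\in W:=V^* .
\]

We regard elements of $W$ as potentials, namely as constant tuples and as linear functions, respectively.

A family of vector fields is \emph{inner} if it equals $X_\lambda$ for a family of potentials $\lambda$. It is \emph{small} if one can achieve $\lambda^\circ=0$. By partitions of unity both properties are local on $U$. The small germs form an ideal in the Lie algebra of inner germs. The quotient Lie algebra is
\[
\g=W/W_0,\qquad W_0:=\{\lambda^\circ: X_\lambda=0\}.
\]
In the foliation case $W_0=0$. We write $\bar\xi\in\g$ for the class of $\xi\in W$, and $A_\xi\in\mathfrak{gl}(V)$ for the linear part of $X_\xi$. Small vector fields have no linear part, so $A_\xi$ only depends on $\bar\xi$.

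An inner family $Y$ defines a smooth map $\bar Y:U\to\g$. It vanishes if and only if $Y$ is small. Indeed, if $\lambda^\circ$ takes values in $W_0$, one can subtract from $\lambda$ a combination $\sum a_j(u)\mu_j$ with the same leading term and with $X_{\mu_j}=0$.

Let $\Sym$ be the group of germs of diffeomorphisms of $(V,0)$ that preserve the model. It acts on inner and on small families, and hence on $\g$.

\begin{Lemma}\label{l:flow}
Let $Y_t$ be an inner family over $U\times I$ with flow $\Phi_t$.
\begin{enumerate}
\item $\Phi_t$ takes values in $\Sym$. Push-forward and pull-back by $\Phi_t$ preserve inner and small families. On $\g$ one has $\frac{d}{dt}(\Phi_t)_*=-\ad(\bar Y_t)\circ(\Phi_t)_*$.
\item For every coordinate vector field $\partial$ on $U$, the family
\[
\partial\Phi_t\circ\Phi_t^{-1}=\int_0^t(\Phi_t\circ\Phi_s^{-1})_*\,\partial Y_s\,ds
\]
is inner.
\end{enumerate}
\end{Lemma}

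\begin{proof}
In the Poisson case $\Phi_t$ is Poisson and $\Phi_t^*X_\lambda=X_{\lambda\circ\Phi_t}$. In the foliation case write $[Y_t,X_i]=\sum_jb_{ij}X_j$. Then
\[
\tfrac{d}{dt}\Phi_t^*X_i=\sum_j(b_{ij}\circ\Phi_t)\,\Phi_t^*X_j .
\]
Solving this linear equation gives $\Phi_t^*X_i=\sum_ja_{ij}X_j$ for an invertible matrix $(a_{ij})$ of families of functions. The formula on $\g$ follows from $\frac{d}{dt}(\Phi_t)_*X=-[Y_t,(\Phi_t)_*X]$. The formula in (2) is variation of constants, and its right-hand side is inner by (1).
\end{proof}

\begin{Definition}
A family $\phi$ of elements of $\Sym$ over $U$ is \emph{admissible} if the one-form $\theta_\phi:=d_U\phi\circ\phi^{-1}$ on $U$ has inner coefficients. It is a \emph{small flow} if it is the time-one flow of a small family over $U\times I$.
\end{Definition}

The map $(u,x)\mapsto(u,\phi_u(x))$ pushes the coordinate vector fields $\partial_a$ of $U$ forward to $\partial_a+\theta_\phi(\partial_a)$. These commute, so $\theta_\phi$ satisfies the \emph{Maurer-Cartan equation}
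\begin{equation}\label{eq:MC}
d\theta+\tfrac12[\theta,\theta]=0 .
\end{equation}
Let $\phi$ be admissible on a ball with centre $u_0$. Integration along rays gives $\phi_u=\Phi_u\circ\phi_{u_0}$, where $\Phi_u$ is the time-one flow of an inner family. By Lemma \ref{l:flow}, admissible families therefore preserve inner families. Since $\theta_{\phi\psi}=\theta_\phi+\phi_*\theta_\psi$, they form a sheaf of groups $\cS$.

Small flows are admissible. They form a group, because the product of the flows $\Phi_t$ of $Y_t$ and $\Psi_t$ of $Z_t$ is the flow of $Y_t+(\Phi_t)_*Z_t$. Let $\cN\subset\cS$ be the sheaf of families that are locally small flows. The small flows over a point form a normal subgroup $N\subset\Sym$, and we set
\[
\Gamma:=\Sym/N .
\]

\subsection{Coupling Data}\label{ss:coupling}

We identify a Poisson structure $\pi$ on $M$ with its graph $D\subset TM\oplus T^*M$, which is spanned by the pairs $(\{f,\cdot\},df)$. Closed two-forms $\sigma$ act on Dirac structures by $e^\sigma(Z,\eta):=(Z,\eta+\iota_Z\sigma)$. If $(Z_t,\eta_t)$ is a time-dependent section of $D$ and $\Psi_t$ is the flow of $Z_t$, then
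\begin{equation}\label{eq:dirac}
\Psi_t^*D=e^{db_t}D,\qquad b_t:=\int_0^t\Psi_s^*\eta_s\,ds .
\end{equation}
This is the integrated form of the fact that $D$ is closed under the Courant bracket, see \cite{Meinrenken}.

Let $(L,\omega)$ be a symplectic leaf and $\varrho:M\to L$ a retraction. A form on $M$ is \emph{horizontal} if it is annihilated by the vectors tangent to the fibres of $\varrho$. We view it as a form on $L$ with values in functions on the fibres. We use the following theorem of Vorobjev (\cite{Vorobjev1}; see \cite{BF} for the language of Dirac structures). Near $L$, the structure $\pi$ is equivalent to a triple $(\pi_v,h,\FF)$ consisting of
\begin{itemize}
\item a Poisson structure $\pi_v$ on the fibres of $\varrho$ that vanishes on $L$,
\item a connection, whose horizontal lifts $h(w)$ are tangent to $L$ and preserve $\pi_v$,
\item a horizontal two-form $\FF$ that restricts to $\omega$ on $L$,
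\end{itemize}
subject to
\begin{equation}\label{eq:coupling}
[h(w),h(w')]-h([w,w'])=X_{\FF(w,w')},\qquad d_h\FF=0 .
\end{equation}
Here $X_f$ is the Hamiltonian vector field for $\pi_v$, and $d_h$ is the covariant differential of horizontal forms. The graph $D$ is spanned by the pairs $(h(w),\iota_w\FF)$ and $(X_f,df-d_hf)$. Each fibre of $\varrho$, equipped with $\pi_v$, is a copy of the transverse Poisson structure. For a horizontal one-form $a$, the triple of $e^{da}D$ is
\begin{equation}\label{eq:gauge}
\bigl(\pi_v,\;h+X_a,\;\FF+d_ha+\tfrac12\{a,a\}\bigr).
\end{equation}

The next Lemma is Vorobjev's version of Moser's argument.

\begin{Lemma}\label{l:moser}
If $a$ is a horizontal one-form that vanishes at the points of $L$, then $D$ and $e^{da}D$ are isomorphic germs of Poisson structures.
\end{Lemma}

\begin{proof}
By \eqref{eq:gauge} all $D_t:=e^{t\,da}D$ are Poisson structures near $L$. Define $Z_t$ by $(Z_t,-a)\in D_t$. It vanishes on $L$. Apply \eqref{eq:dirac} to the section $(Z_t,-a-t\,\iota_{Z_t}da)$ of $D$. This gives $db_t=-t\,\Psi_t^*da$, and hence $\Psi_1^*D_1=D$.
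\end{proof}

\section{Choice of Potential}\label{s:small}

The aim of this Section is to show that the sheaf $\cN$ has no cohomology. The generating vector field of a small flow is far from unique, and it need not vanish where the time-one flow is the identity. So cutting it off does not help. We look for a better parametrization of $\cN$.

Let $B\subset W$ be the set of all $\xi$ such that $\|A_\xi\|<1$ in the Euclidean operator norm and, in the foliation case, all eigenvalues of $\ad(\bar\xi)$ have modulus less than $1$. It is an open star-shaped neighbourhood of $0$.

\begin{Proposition}\label{prop:chart}
To every family of potentials $\lambda$ with $\lambda^\circ\in B$ one can assign a family of diffeomorphisms $E_\lambda$, compatibly with restriction, such that:
\begin{itemize}
\item[(a)] If $\lambda^\circ=0$, then $E_\lambda$ is a small flow.
\item[(b)] Let $\mu$ be a family of potentials over $U\times I$ with constant leading term $\xi\in B$. Then the time-one flow of $X_\mu$ equals $E_\lambda$ for a family $\lambda$ over $U$ with $\lambda^\circ=\xi$.
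\item[(c)] $E_\lambda$ is the identity near a point $(u,0)$ if and only if $X_\lambda$ vanishes near $(u,0)$.
\end{itemize}
\end{Proposition}

\begin{proof}
For $p\in W$ let $e_t(p,\cdot)$ be the flow of $X_p$. We first note that for $(p,y)$ close to $B\times\{0\}$
\begin{equation}\label{eq:period}
e_1(p,y)=y\quad\Longleftrightarrow\quad X_p(y)=0 .
\end{equation}
Indeed, the trajectory $\gamma(t)=e_t(p,y)$, $t\in I$, stays in a region where the derivative of $X_p$ has norm at most some $\ell<1$. If $\gamma(1)=\gamma(0)$, then $\dot\gamma$ has mean zero. Hence $\max|\dot\gamma|\le\max|\ddot\gamma|\le\ell\max|\dot\gamma|$, and $\dot\gamma=0$.

In the rest of the proof we suppress the parameter $u$. All constructions depend smoothly on it.

\medskip\noindent{\bf Foliation case.}
Put $E_\lambda(x):=e_1(\lambda(x),x)$. Since $e_1(p,0)=0$ for all $p$, the derivative of $E_\lambda$ at $0$ is $\exp(A_{\lambda^\circ})$. So $E_\lambda$ is a germ of a diffeomorphism, and (c) follows from \eqref{eq:period}.

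By Lemma \ref{l:flow} there is a smooth matrix $J(p,x)$ with
\[
\frac{\partial e_1}{\partial p_j}(p,x)=\sum_kJ_{kj}(p,x)\,X_k(e_1(p,x)),\qquad J(p,0)=\int_0^1e^{-s\ad(p)}\,ds .
\]
The matrix $J(p,0)$ is invertible for $p\in B$, and $J(p,0)\,p=p$. By the chain rule, $E_{\lambda_t}$ is the flow of $X_{\mu_t}$ provided that $\lambda_0=0$ and
\begin{equation}\label{eq:ode}
J(\lambda_t(x),x)\,\dot\lambda_t(x)=\mu_t\bigl(e_1(\lambda_t(x),x)\bigr).
\end{equation}
For (a), take $\lambda_t=t\lambda$ and read \eqref{eq:ode} as the definition of $\mu_t$. Then $\mu_t^\circ=0$. For (b), read \eqref{eq:ode} as an ordinary differential equation for $\lambda_t(x)$ with parameter $x$. At $x=0$ its solution is $t\xi$, which stays in $B$. Hence the solution exists on $I$ for all $x$ close to $0$.

\medskip\noindent{\bf Poisson case.}
Following \cite{Karasev}, set $x:=\int_0^1e_t(p,y)\,dt$. At $y=0$ the $y$-derivative of $x$ is $\int_0^1\exp(tA_p)\,dt$, which is invertible for $p\in B$. So $(x,p)$ are coordinates near $\{0\}\times B$. Define
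\[
\alpha(x,p):=y,\qquad\beta(x,p):=e_1(p,y).
\]
Both maps vanish for $x=0$ and have invertible $x$-derivative there. Both equal $x$ for $p=0$. We can therefore define a germ of a diffeomorphism $E_\lambda$ by
\[
E_\lambda\bigl(\alpha(x,d_x\lambda)\bigr):=\beta(x,d_x\lambda).
\]
By \eqref{eq:period}, $\alpha(x,p)=\beta(x,p)$ holds if and only if $X_p(y)=0$. This happens if and only if $X_p(x)=0$, and then $x=y$. Taking $p=d_x\lambda$ proves (c).

Let $\Omega:=\sum dp_i\wedge dx^i$. For a function $f$ on $V$ define $Z_f$ by $\iota_{Z_f}\Omega=d(f\circ\beta)$. We claim that
\begin{equation}\label{eq:karasev}
d\alpha(Z_f)=0,\qquad d\beta(Z_f)=X_f .
\end{equation}
Fix $(y,p)$. Let $T_t$ be the derivative of $e_t(p,\cdot)$ at $y$, and let $\Pi:V^*\to V$ be the skew map $d_yf\mapsto X_f(y)$. To a tangent vector $v=(\delta y,\delta p)$ assign $a(t):=\int_0^tT_s^*\delta p\,ds$. Since $e_s(p,\cdot)$ is Poisson, the variation of $e_t(p,y)$ along $v$ is $T_t(\delta y+\Pi a(t))$. For a second tangent vector $v'$ we get
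\begin{align*}
\Omega(v,v')&=\int_0^1\bigl(\langle\dot a,\delta y'+\Pi a'\rangle-\langle\dot a',\delta y+\Pi a\rangle\bigr)\,dt\\
&=\langle a(1),\delta y'+\Pi a'(1)\rangle-\langle a'(1),\delta y\rangle .
\end{align*}
The map $\delta p\mapsto a(1)$ is invertible, so there is a vector $v$ with $\delta y=0$ and $a(1)=T_1^*df$. It satisfies $\iota_v\Omega=d(f\circ\beta)$ and $d\beta(v)=T_1\Pi T_1^*df=X_f$. This proves \eqref{eq:karasev}.

Given $\mu_t$, let $\Phi_t$ be the flow of $X_{\mu_t}$, and let $\Lambda_t$ be the image of $\{p=0\}$ under the flow of $Z_{\mu_t}$. The submanifold $\Lambda_t$ is Lagrangian, and $\beta=\Phi_t\circ\alpha$ on it by \eqref{eq:karasev}. Hence $\Phi_t=E_{\lambda_t}$ whenever $\Lambda_t$ is the graph of $d\lambda_t$. This is the case if $\lambda_0=0$ and $\lambda_t$ solves the Hamilton-Jacobi equation
\[
\dot\lambda_t(x)=\mu_t\bigl(\beta(x,d_x\lambda_t)\bigr).
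\]
For (a), take $\lambda_t=t\lambda$ and solve this equation for $\mu_t$. Then $\mu_t\in\m^2$.

For (b), note that $Z_{\mu_t}$ is tangent to $\{x=0\}$, where it is given by $\dot p=(\partial_x\beta(0,p))^*\xi$. The flow of $X_p$ preserves the function $p$, so $\langle p,\beta(x,p)\rangle=\langle p,x\rangle$. Thus $(\partial_x\beta(0,p))^*p=p$, and the trajectory of the origin is $(0,t\xi)$. It stays in $\{0\}\times B$, so $\Lambda_t$ is defined for all $t\in I$. The restriction of $\alpha$ to $\Lambda_t$ is a local diffeomorphism, while $d\alpha$ annihilates the tangent spaces of $\{x=0\}$. Therefore $\Lambda_t$ is a graph over the $x$-space. Being Lagrangian, it is the graph of $d\lambda_t$ for a unique $\lambda_t\in\m$, and $\lambda_t^\circ=t\xi$.
\end{proof}

As a first consequence, $\Gamma$ is a Lie group. We identify the Lie algebra of a Lie group with its right-invariant vector fields.

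\begin{Proposition}\label{prop:group}
$\Gamma$ is a Lie group with Lie algebra $\g$, possibly with uncountably many components. On every manifold there is an exact sequence
\[
1\to\cN\to\cS\to\underline{\Gamma}\to1,
\]
where $\underline\Gamma$ is the sheaf of smooth maps to $\Gamma$. If $\xi\in B$ and $\exp(\bar\xi)=1$ in $\Gamma$, then $\bar\xi=0$.
\end{Proposition}

\begin{proof}
Let $G$ be the simply connected Lie group with Lie algebra $\g$. An inner family $Y_t$ over $I$ has a flow $\Phi_t$. It also defines a path $g_t$ in $G$ by $\dot g_tg_t^{-1}=\bar Y_t$, $g_0=1$. We claim that the class of $\Phi_1$ in $\Gamma$ only depends on $g_1$.

Take two families with the same $g_1$, and a homotopy $g_{s,t}$ with fixed end points between their paths. Lift $\partial_tg\,g^{-1}$ to an inner family $Y_{s,t}$ that equals the given ones for $s=0,1$. Its flow $\Phi_{s,t}$ is admissible. The forms $\bar\theta_\Phi$ and $dg\,g^{-1}$ both satisfy \eqref{eq:MC}. They have the same $dt$-component, and their $ds$-components vanish at $t=0$. So they coincide. In particular the $ds$-component of $\theta_\Phi$ is small at $t=1$, and $\Phi_{1,1}\circ\Phi_{0,1}^{-1}\in N$. This proves the claim. We obtain a map $q:G\to\Gamma$, which is a homomorphism by concatenation of paths.

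Suppose that $\xi\in B$ and $q(\exp\bar\xi)=1$. Then $e_1(\xi,\cdot)=\Psi_1$, where $\Psi_t$ is the flow of a small family $Z_t$. The loop $\Psi_t^{-1}\circ e_t(\xi,\cdot)$ is the flow of $\Psi_t^*(X_\xi-Z_t)$. By Lemma \ref{l:flow} this family differs from $X_\xi$ by a small family. Proposition \ref{prop:chart} (b) and (c) give a potential with $\lambda^\circ=\xi$ and $X_\lambda=0$. Hence $\bar\xi=0$.

It follows that the kernel of $q$ is discrete, so $\Gamma_0:=q(G)$ is a Lie group. Conjugation by $\phi\in\Sym$ acts on $\Gamma_0$ by the automorphism that integrates $\phi_*:\g\to\g$. Thus $\Gamma$ is a Lie group with identity component $\Gamma_0$.

Let $\phi$ be admissible on a ball with centre $u_0$. By \eqref{eq:MC} we can write $\bar\theta_\phi=dg\,g^{-1}$ with $g(u_0)=1$. Then $[\phi_u]=q(g(u))[\phi_{u_0}]$ depends smoothly on $u$. If this class is identically $1$, then $\theta_\phi$ is small and $\phi_{u_0}\in N$, so $\phi$ is a small flow. Hence the kernel of $\cS\to\underline\Gamma$ is $\cN$. Finally, every smooth map to $\Gamma$ is locally of the form $\exp(\overline{\xi(u)})[\phi_0]$. This is the class of the admissible family $e_1(\xi(u),\cdot)\circ\phi_0$.
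\end{proof}

\begin{Proposition}\label{prop:soft}
Let $\mathcal X$ be a sheaf of sets on a manifold $U$ that is locally isomorphic to $\cN$. Every section of $\mathcal X$ defined near a closed subset $C_0\subset U$ agrees near $C_0$ with a global section. In particular, $\mathcal X$ has a global section.
\end{Proposition}

\begin{proof}
First let $\phi$ be a section of $\cN$ near a compact set $C$. We show that it agrees near $C$ with a small flow over $U$. Write $C=C_1\cup\dots\cup C_m$, where each $C_j$ is compact and has an open neighbourhood $O_j$ over which $\phi$ is a small flow.

Suppose that $\psi$ is a small flow over $U$ that agrees with $\phi$ near $C':=C_1\cup\dots\cup C_{j-1}$. Then $\psi^{-1}\phi$ is a small flow over $O_j$. By Proposition \ref{prop:chart} (b) it equals $E_\lambda$ with $\lambda^\circ=0$. Choose $\chi\in C^\infty_c(O_j)$ equal to $1$ near $C_j$. By (a), $E_{\chi\lambda}$ is a small flow over $U$. It agrees with $\psi^{-1}\phi$ near $C_j$. Near $C'\cap O_j$ we have $E_\lambda=\id$, so $X_\lambda=0$ by (c). Since $\chi$ is constant on the fibres, $X_{\chi\lambda}=\chi X_\lambda$ vanishes near $C'$. By (c) again, $E_{\chi\lambda}=\id$ near $C'$. Therefore $\psi\circ E_{\chi\lambda}$ agrees with $\phi$ near $C'\cup C_j$. Induction on $j$ proves the assertion.

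The general case follows by the usual argument that softness is a local property (\cite[II.3.4]{Godement}). Choose a locally finite cover of $U$ by compact sets $C_1,C_2,\dots$ with open neighbourhoods $U_n$ on which $\mathcal X\cong\cN$. Suppose the section has been extended to a neighbourhood of $C':=C_0\cup\dots\cup C_{n-1}$. By the first part there is a section over $U_n$ that agrees with it near the compact set $C'\cap C_n$. The two sections glue near $C'\cup C_n$. By local finiteness this process defines a global section.
\end{proof}

\begin{Definition}
An \emph{$\cS$-bundle} over $L$ is a germ of a retraction $\varrho:M\to L$, together with a maximal atlas of fibre-preserving charts $U\times V\to M$, $U\subset L$, whose transition functions are admissible. The classes of the transition functions in $\Gamma$ define a principal $\Gamma$-bundle $P(M)$ over $L$, the \emph{holonomy bundle}.
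\end{Definition}

The charts of an $\cS$-bundle form an $\cS$-torsor on $L$. Conversely, every torsor arises in this way. To see this, take a cocycle $(\phi_{ji})$ that represents it. The linear parts of the $\phi_{ji}$ define a vector bundle with trivializations $\tau_i$. For a subordinate partition of unity $(\chi_j)$, the maps $\psi_i:=\sum_j\chi_j\,\tau_j\circ\phi_{ji}$ have fibre derivative $\tau_i$ at $0$. So they are charts near the zero section, and they satisfy $\psi_j\circ\phi_{ji}=\psi_i$.

\begin{Corollary}\label{cor:lift}
Let $M_0$ and $M_1$ be $\cS$-bundles over $L$.
\begin{enumerate}
\item Every isomorphism $\kappa:P(M_0)\to P(M_1)$ lifts to an isomorphism of $\cS$-bundles.
\item Any two lifts of $\kappa$ are joined by a path of lifts that is admissible, in charts, as a family over $L\times I$.
\item Every principal $\Gamma$-bundle over $L$ is the holonomy bundle of an $\cS$-bundle.
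\end{enumerate}
\end{Corollary}

\begin{proof}
By Proposition \ref{prop:group} the sheaf of lifts of $\kappa$ is locally isomorphic to $\cN$. So (1) follows from Proposition \ref{prop:soft}. For (2), apply the same Proposition on $L\times\R$ with $C_0=L\times\{0,1\}$.

For (3), cover $L$ by open sets $U_1,U_2,\dots$ over which the bundle is trivial. Suppose it has been lifted to an $\cS$-torsor over $U':=U_1\cup\dots\cup U_{n-1}$. Over $U_n$ there is the trivial lift. By (1) the two lifts are isomorphic over $U'\cap U_n$, so they glue to a lift over $U'\cup U_n$. The union over all $n$ is a lift over $L$.
\end{proof}

\section{Choice of Tubular Neighbourhood}\label{s:tubular}

A \emph{singular foliation} $\cF$ on $M$ is a locally finitely generated sheaf of modules of vector fields that is closed under the Lie bracket. Let $L$ be an embedded leaf. By the splitting theorem (\cite[Section 1.2]{AZ1}), $\cF$ is isomorphic near each point of $L$ to a product $TU\times\cT$ on $U\times V$. This product is generated by the vector fields on $U\subset L$ and by $\cT$. The isomorphism class of the transverse model $\cT$ is the same at all points of $L$.

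To obtain an $\cS$-bundle one has to choose a retraction onto $L$. The next Proposition adapts the isotopy argument of \cite[Section 4]{Schaetz} and shows that this choice does not matter.

\begin{Proposition}\label{prop:retraction}
Let $\varrho_0$ and $\varrho_1$ be two germs of retractions $M\to L$.
\begin{enumerate}
\item If $L$ is a leaf of a singular foliation $\cF$, there is an automorphism $\Psi$ of the germ of $\cF$ with $\varrho_1\circ\Psi=\varrho_0$.
\item If $L$ is a symplectic leaf of a Poisson structure with graph $D$, there is a germ of a diffeomorphism $\Psi$, equal to the identity on $L$, with $\varrho_1\circ\Psi=\varrho_0$ and $\Psi^*D=e^{da}D$. Here $a$ is a one-form that is horizontal for $\varrho_0$ and vanishes at the points of $L$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Join $\varrho_0(x)$ and $\varrho_1(x)$ by the short geodesic of a Riemannian metric on $L$. This gives a path of germs of retractions $\varrho_s$. The section $w_s:=-\partial_s\varrho_s$ of $\varrho_s^*TL$ vanishes on $L$. Let $Z_s$ be a vector field that is tangent to $L$ and satisfies $d\varrho_s(Z_s)=w_s$. Then $Z_s$ vanishes on $L$, and its flow $\Psi_s$ satisfies $\varrho_s\circ\Psi_s=\varrho_0$.

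(1) The elements of $\cF$ span $TL$. So the linear equation $d\varrho_s(Z_s)=w_s$ has local solutions in $\cF$, with coefficients that depend smoothly on $s$. Glue them by a partition of unity. The flow preserves $\cF$, by the linear equation in the proof of Lemma \ref{l:flow}.

(2) Let $h_s$ and $\FF_s$ belong to the coupling data for $\varrho_s$. Take the section $(Z_s,\eta_s):=(h_s(w_s),\iota_{w_s}\FF_s)$ of $D$. The form $\eta_s$ is horizontal for $\varrho_s$ and vanishes at the points of $L$. Hence $\Psi_s^*\eta_s$ is horizontal for $\varrho_0$, and \eqref{eq:dirac} gives the result.
\end{proof}

Fix a retraction $\varrho$. By the splitting theorem and Proposition \ref{prop:retraction}, applied over small open subsets of $L$, there are \emph{fibre-preserving} isomorphisms $TU\times\cT\to\cF$ near every point of $L$. A family $\phi$ is an automorphism of $TU\times\cT$ if and only if it is admissible. Indeed, it maps $\partial_a$ to $\partial_a+\theta_\phi(\partial_a)$, and the vertical elements of $TU\times\cT$ are exactly the inner families. So these isomorphisms are the charts of an $\cS$-bundle. We denote its holonomy bundle by $P(\cF)$.

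\begin{Theorem}\label{thm:foliations}
Let $L$ be a connected manifold and $\cT$ a transverse model with Lie group $\Gamma$. The assignment $\cF\mapsto P(\cF)$ is a bijection between
\begin{itemize}
\item the isomorphism classes of germs of smooth singular foliations that have $L$ as an embedded leaf with transverse model $\cT$, and
\item the isomorphism classes of principal $\Gamma$-bundles over $L$.
\end{itemize}
\end{Theorem}

\begin{proof}
By Proposition \ref{prop:retraction}, an isomorphism of germs can be corrected so that it intertwines any two given retractions. It is then an isomorphism of $\cS$-bundles. So the assignment is well defined and independent of $\varrho$.

An isomorphism of $\cS$-bundles is an isomorphism of the foliations. Hence Corollary \ref{cor:lift} (1) gives injectivity. On any $\cS$-bundle the products $TU\times\cT$ in the charts agree on overlaps, and they define a germ of a singular foliation with leaf $L$. Hence Corollary \ref{cor:lift} (3) gives surjectivity.
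\end{proof}

\section{Choice of Connection}\label{s:connection}

We turn to the Poisson case. Fix a connected symplectic manifold $(L,\omega)$ and a transverse model $\pi_V$.

An $\cS$-bundle $M$ carries a fibrewise Poisson structure $\pi_v$. We call a connection on $M$ \emph{inner} if in the charts it has the form $h(\partial_a)=\partial_a+Y_a$ with inner families $Y_a$. This does not depend on the chart. By partitions of unity inner connections exist, and any two differ by $X_a$, where $a$ is a horizontal one-form that vanishes on $L$.

Now let $\pi$ be a Poisson structure with leaf $(L,\omega)$ and transverse model $\pi_V$. Fix a retraction and let $(\pi_v,h,\FF)$ be the coupling data.

\begin{Lemma}\label{l:charts}
The fibrewise Poisson charts $U\times V\to M$ in which $h$ is inner form an $\cS$-bundle.
\end{Lemma}

\begin{proof}
Let $U$ be a ball with centre $0$. Identify the fibre over $0$ with $(V,\pi_V)$ and extend this identification by parallel transport along rays. The resulting chart is fibrewise Poisson. In it $h(\partial_a)=\partial_a+Y_a$ with $\sum_au^aY_a=0$. Then \eqref{eq:coupling} gives
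\[
Y_a(u)=\int_0^1t\sum_bu^b\,X_{\FF(\partial_b,\partial_a)}(tu)\,dt,
\]
which is inner. A transition function $\phi$ changes $Y$ into $\theta_\phi+\phi_*Y$. Since $\phi$ is fibrewise Poisson, $\phi_*Y$ is inner. So $\theta_\phi$ is inner as well.
\end{proof}

We denote the holonomy bundle of this $\cS$-bundle by $P(\pi)$. By \eqref{eq:gauge}, the transformations $e^{da}$ do not change the $\cS$-bundle. So by Proposition \ref{prop:retraction} the isomorphism class of $P(\pi)$ is an invariant of the germ of $\pi$.

Let $\Cas\subset\m$ be the vector space of Casimir functions of $\pi_V$ that vanish at $0$. The group $\Gamma$ acts on $\Cas$, and $\Gamma_0$ acts trivially. Hence a principal $\Gamma$-bundle $P$ defines a local system $\Cas_P$ on $L$. Let $M$ be an $\cS$-bundle with holonomy bundle $P$. A \emph{Casimir form} on $M$ is a horizontal form that vanishes on $L$ and whose values are Casimir functions of $\pi_v$. On Casimir forms, $d_h$ is the same for all inner connections. In a chart it is the de Rham differential of $U$. By the Poincar\'e lemma and partitions of unity, the Casimir forms compute $H^\bullet(L,\Cas_P)$.

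The curvature of an inner connection $h$ is inner. So it equals $X_\FF$ for a horizontal two-form $\FF$ that restricts to $\omega$, and $\FF$ is unique up to a Casimir form. By the Bianchi identity and $d\omega=0$, the form $d_h\FF$ is a Casimir form. It is closed, since $d_h^2\FF=\{\FF,\FF\}=0$. It does not change if $(h,\FF)$ is replaced by \eqref{eq:gauge}. Hence its class is independent of $h$ and $\FF$. By Corollary \ref{cor:lift} it only depends on $P$, and we denote it by
\[
o(P)\in H^3(L,\Cas_P).
\]

If $\gamma$ is a closed Casimir two-form, the triple $(\pi_v,h,\FF+\gamma)$ again satisfies \eqref{eq:coupling}. We call the corresponding Poisson structure $\pi^\gamma$, with graph $D^\gamma$, the \emph{twist} of $\pi$ by $\gamma$. By \eqref{eq:gauge}, twisting commutes with the transformations $e^{da}$, and $D^{d_hb}=e^{db}D$ for a Casimir one-form $b$. By Lemma \ref{l:moser} the isomorphism class of $\pi^\gamma$ therefore only depends on the cohomology class of $\gamma$. Classes of this kind appear in Vorobjev's equivalence criteria (\cite{Vorobjev2}).

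\begin{Proposition}\label{prop:class}
Let $\pi_0$ and $\pi_1$ be germs as above, with graphs $D_0,D_1$ and with fixed retractions. Let $\kappa:P(\pi_0)\to P(\pi_1)$ be an isomorphism and $k$ a lift of $\kappa$. Then
\begin{equation}\label{eq:compare}
k^*D_1=e^{da}D_0^\gamma
\end{equation}
for a horizontal one-form $a$ that vanishes on $L$ and a closed Casimir two-form $\gamma$. The class
\[
c(\kappa):=[\gamma]\in H^2(L,\Cas_{P(\pi_0)})
\]
only depends on $\kappa$.
\end{Proposition}

\begin{proof}
Let $(\pi_v,h_0,\FF_0)$ and $(\pi_v,h_1,\FF_1)$ be the triples of $D_0$ and $k^*D_1$. Both connections are inner, so $h_1=h_0+X_a$. Put
\[
\gamma:=\FF_1-\bigl(\FF_0+d_{h_0}a+\tfrac12\{a,a\}\bigr).
\]
Both terms on the right satisfy \eqref{eq:coupling} for $h_1$ and restrict to $\omega$. So $\gamma$ is a closed Casimir form, and \eqref{eq:compare} holds. The form $a$ is unique up to a Casimir one-form, and such a change alters $\gamma$ by an exact form.

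Let $k'$ be another lift. By Corollary \ref{cor:lift} (2), $k'=\Phi_1\circ k$, where $\Phi_t$ is the flow of a vertical vector field that is inner in the charts. By a partition of unity this vector field is $X_{f_t}$ for functions $f_t$ that vanish on $L$. Let $h$ be the connection of $D_1$, and apply \eqref{eq:dirac} to the section $(X_{f_t},df_t-d_hf_t)$ of $D_1$. We obtain
\[
\Phi_1^*D_1=e^{da'}D_1,\qquad a':=-\int_0^1\Phi_t^*(d_hf_t)\,dt .
\]
The form $a'$ is horizontal and vanishes on $L$. So \eqref{eq:compare} holds for $k'$ with $a+k^*a'$ and the same $\gamma$.
\end{proof}

\begin{Theorem}\label{thm:poisson}
Consider germs of smooth Poisson structures that have $(L,\omega)$ as an embedded symplectic leaf with transverse model $\pi_V$.
\begin{enumerate}
\item A principal $\Gamma$-bundle $P$ over $L$ is the holonomy bundle of such a germ if and only if $o(P)=0$.
\item Up to isomorphism, the germs whose holonomy bundle is isomorphic to $P(\pi)$ are exactly the twists $\pi^\gamma$ with $[\gamma]\in H^2(L,\Cas_{P(\pi)})$.
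\item Two germs $\pi_0$ and $\pi_1$ are isomorphic if and only if there is an isomorphism $\kappa:P(\pi_0)\to P(\pi_1)$ with $c(\kappa)=0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) For $P=P(\pi)$ the coupling data satisfy $d_h\FF=0$. Conversely, lift $P$ to an $\cS$-bundle by Corollary \ref{cor:lift} (3), and choose $h$ and $\FF$. If $o(P)=0$, we can add a Casimir form to $\FF$ so that $d_h\FF=0$. The resulting triple defines the desired germ.

(2) A twist has the same $\cS$-bundle as $\pi$. The converse follows from Corollary \ref{cor:lift} (1), Proposition \ref{prop:class} and Lemma \ref{l:moser}.

(3) If $c(\kappa)=0$, then $\pi_1\cong\pi_0^\gamma$ with $\gamma$ exact, so $\pi_1\cong\pi_0$. Conversely, let $\Theta$ be an isomorphism from $\pi_0$ to $\pi_1$, and let $\varrho_0,\varrho_1$ be the chosen retractions. Apply Proposition \ref{prop:retraction} (2) to $\pi_0$ and the retractions $\varrho_0$ and $\varrho_1\circ\Theta$. The map $k:=\Theta\circ\Psi$ is fibre-preserving and satisfies $k^*D_1=e^{da}D_0$. So it is an isomorphism of $\cS$-bundles, and the induced $\kappa$ has $c(\kappa)=0$.
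\end{proof}

\section{Stability}\label{s:stability}

We now compare the holonomy bundle with data of first order. Taking the derivative at $0$ defines a homomorphism $\Gamma_0\to GL(V)$. Let $K$ be its kernel and $K_0$ the identity component of $K$. We call a model $\cT$ \emph{analytic} if in some coordinates it is generated by real analytic vector fields.

\begin{Lemma}\label{l:contractible}
The group $K_0$ is contractible for every Poisson model and for every analytic model $\cT$.
\end{Lemma}

\begin{proof}
A connected Lie group is homotopy equivalent to a maximal compact subgroup. So if $K_0$ is not contractible, it contains a circle. Then there is $\xi\in W$ with $A_\xi=0$, $\bar\xi\ne0$ and $\exp(\bar\xi)=1$. By Proposition \ref{prop:group} it suffices to show that $\xi\in B$. In the Poisson case this is clear.

In the foliation case we show that $\ad(\bar\xi)$ is nilpotent. Apply the Artin-Rees lemma to the analytic module spanned by the analytic generators. It gives an $n$ such that every element of this module that vanishes to order $n$ lies in $\m\cT$. The same then holds for elements of $\cT$, as one sees by replacing their coefficients by Taylor polynomials. Since $X_\xi$ has no linear part, the bracket with $X_\xi$ raises the order of vanishing. Hence $\ad(\bar\xi)^n=0$.
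\end{proof}

If $\cT$ has no linear part, then $K_0=\Gamma_0$. The following Corollary contains Haefliger's classification, which is the case $\cT=0$.

\begin{Corollary}\label{cor:quadratic}
Let $\cT$ be an analytic model whose elements have no linear part. Germs of singular foliations along $L$ with transverse model $\cT$ are classified by conjugacy classes of homomorphisms $\pi_1(L)\to\Gamma/\Gamma_0$.
\end{Corollary}

\begin{proof}
By Lemma \ref{l:contractible}, $\Gamma_0$ is contractible. Fibre bundles with contractible fibre have sections. So the proof of Corollary \ref{cor:lift} shows that principal bundles for $\Gamma$ and for the discrete group $\Gamma/\Gamma_0$ have the same isomorphism classes. Now apply Theorem \ref{thm:foliations}.
\end{proof}

Every vector field tangent to $L$ induces a linear vector field on the normal bundle $\nu$ of $L$. The \emph{linearization} of $\cF$ is the sheaf of linear vector fields induced by elements of $\cF$. For a Poisson structure we take for $\cF$ the module generated by the Hamiltonian vector fields.

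\begin{Definition}
Two germs along $L$ \emph{agree transversally and to first order} if there is an isomorphism $\nu_0\to\nu_1$ of their normal bundles that identifies the linearizations and that, at one point $x_0\in L$, is the derivative of an isomorphism between the structures induced on transversals through $x_0$.
\end{Definition}

\begin{Proposition}\label{prop:first}
Let $L$ be simply connected and $K_0$ contractible. Two germs that agree transversally and to first order have isomorphic holonomy bundles.
\end{Proposition}

\begin{proof}
Choose retractions that have the given transversals as fibres over $x_0$. Identify both transversals with the model, compatibly with the given isomorphism. This singles out a point in each of the holonomy bundles $P_0$ and $P_1$. Let $Q_i\subset P_i$ be the connected component of this point. Since $L$ is simply connected, $Q_i$ is a principal $\Gamma_0$-bundle. It suffices to show that $Q_0\cong Q_1$.

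The derivatives of the charts define an injective immersion of $Q_i/K$ into the frame bundle of $\nu_i$. In a chart, the linearization is spanned over $C^\infty(U)$ by the $\partial_a$ and the linear vector fields $A_\xi$, $\xi\in W$. In the Poisson case this follows from the description of $D$ in Subsection \ref{ss:coupling} and from Lemma \ref{l:charts}. So the linearization spans a distribution of constant rank on the frame bundle, and $Q_i/K$ is a connected integral manifold of it. The translates of $Q_i/K$ under $GL(V)$ partition the frame bundle. Hence $Q_i/K$ is the whole leaf through the chosen frame at $x_0$.

It follows that the isomorphism $\nu_0\to\nu_1$ restricts to an isomorphism $Q_0/K\to Q_1/K$ of principal $\Gamma_0/K$-bundles. Its fibrewise equivariant lifts $Q_0\to Q_1$ form a fibre bundle over $L$ with fibre $K$. Since $L$ is simply connected, each component of this bundle has fibre $K_0$. So it has a section.
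\end{proof}

\begin{Corollary}\label{cor:reeb}
Let $L$ be a simply connected embedded leaf of a smooth singular foliation $\cF$ with analytic transverse model $\cT$. Every germ that agrees with $\cF$ transversally and to first order is isomorphic to $\cF$. In particular:
\begin{enumerate}
\item If $\cT$ has no linear part, then $\cF$ is isomorphic near $L$ to the product $TL\times\cT$.
\item If $\cT$ is isomorphic to the module generated by its linear parts, then $\cF$ is isomorphic near $L$ to the foliation of $\nu$ generated by its linearization.
\end{enumerate}
\end{Corollary}

\begin{proof}
The first statement follows from Lemma \ref{l:contractible}, Proposition \ref{prop:first} and Theorem \ref{thm:foliations}. Part (1) is also a special case of Corollary \ref{cor:quadratic}. In (2), the derivative of the given isomorphism preserves the space of linear parts. After composing with the inverse of this derivative, we may assume that it is the identity. Then the two foliations agree transversally and to first order.
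\end{proof}

For compact $L$ and $\cT=0$, part (1) is Reeb's theorem for a simply connected leaf. Analyticity of $\cT$ enters only through Lemma \ref{l:contractible}, and we do not know whether it can be dropped there. It is not needed in Theorem \ref{thm:foliations}, nor in the Poisson case.

\begin{Corollary}\label{cor:poisson}
Let $(L,\omega)$ be a simply connected embedded symplectic leaf of two smooth Poisson structures $\pi_0$ and $\pi_1$ that agree transversally and to first order. Then $\pi_1$ is isomorphic near $L$ to a twist $\pi_0^\gamma$. If $H^2(L,\R)$ is finite dimensional, with a basis represented by closed two-forms $\omega_1,\dots,\omega_b$, one can take
\[
\gamma=c_1\omega_1+\dots+c_b\omega_b,\qquad c_i\in\Cas .
\]
In particular $\pi_0\cong\pi_1$ if $H^2(L,\R)=0$, or if all Casimir functions of the transverse model are constant.
\end{Corollary}

\begin{proof}
Combine Lemma \ref{l:contractible}, Proposition \ref{prop:first} and Theorem \ref{thm:poisson} (2). Since $L$ is simply connected, the local system $\Cas_P$ is constant. If $H^2(L,\R)$ is finite dimensional, its second cohomology is therefore $H^2(L,\R)\otimes\Cas$.
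\end{proof}

Two cases deserve mention. If the transverse model of $\pi_1$ is linearizable, one can take for $\pi_0$ Vorobjev's first order model (\cite{Vorobjev1}). If the transverse model has no linear part, one can take the product of $(L,\omega)$ and $(V,\pi_V)$. In that case, around a compact simply connected leaf, $\pi_1$ is isomorphic to
\[
(\omega+c_1\omega_1+\dots+c_b\omega_b)^{-1}+\pi_V\qquad\text{on }L\times V
\]
for finitely many Casimir functions $c_i$ of $\pi_V$.

\end{document}
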